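\documentclass[a4paper,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\eps}{\varepsilon}

\title{On the upper bound conjecture for cubical polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many faces can a cubical $d$-polytope with $2^n$ vertices have?
Kalai conjectured that the maximum is attained by the neighborly cubical polytopes.
We construct convex counterexamples in every dimension $d\ge 5$, which leaves only the case $d=4$.
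In dimension five our polytopes exceed the conjectured number of edges, of facets, and of all faces in between, by a factor $\frac54-o(1)$.
From dimension nine on, the conjectured number of edges is exceeded by a power of $n$.
\end{abstract}

\section{Introduction}

The face numbers of a simplicial polytope with a given number of vertices lie between those of a stacked polytope and those of a neighborly one; the upper bound is McMullen's theorem~\cite{McM70}.
A polytope is \emph{cubical} if its proper faces are combinatorial cubes, and Jockusch~\cite{Joc93} raised both extremal problems for this class.

Much is now known about lower bounds.
Adin~\cite{Adi96} introduced the cubical $g$-vector, and Adin, Kalmanovich and Nevo~\cite{AKN19} showed that the closed cone spanned by the cubical $g$-vectors of polytopes contains the nonnegative orthant.
Very recently Folkerts~\cite{Fol26} proved Jockusch's lower bound conjecture.
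Here we study upper bounds in terms of the number of vertices. These are nonlinear, and cannot be read off from the cone.

For $n\ge d$, Babson, Billera and Chan~\cite{BBC97} constructed cubical $(d-1)$-spheres with the $(\lfloor d/2\rfloor-1)$-skeleton of the $n$-cube.
Joswig and Ziegler~\cite{JZ00} constructed cubical $d$-polytopes $C^n_d$ with this property, the \emph{neighborly cubical polytopes}. Thus
\[
f_i(C^n_d)=\binom ni 2^{n-i}\qquad (0\le i\le \lfloor d/2\rfloor-1).
\]

\begin{conjecture}[{Kalai, see~\cite[Conjecture 4.2]{BBC97}}]\label{conj:K}
Every cubical $d$-polytope $Q$ with $2^n$ vertices satisfies $f_i(Q)\le f_i(C^n_d)$ for all $i$.
\end{conjecture}

The conjecture was originally made for cubical spheres, where it is false.
Joswig and Ziegler found a $3$-sphere with $64$ vertices that violates it, and Avvakumov and Hubard~\cite{AH25} showed that for spheres even the predicted order of growth is wrong.
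For polytopes it is trivial when $d\le 3$, it holds when $n=d+1$~\cite{JZ00}, and it is listed as open in~\cite{Fol26}.
Our main result is that it fails as early as dimension five.

\begin{theorem}\label{thm:five}
Fix $d\ge 5$. For all large $n$ there is a cubical $d$-polytope $Q_n$ with $2^n$ vertices and
\[
f_1(Q_n)\ge\left(\tfrac54-o(1)\right)f_1(C^n_d).
\]
For $d=5$ the same inequality holds for $f_2$, $f_3$ and $f_4$.
\end{theorem}

In higher dimensions the conjecture cannot be repaired by a constant factor.

\begin{theorem}\label{thm:power}
Fix $i,k\ge1$ and $d\ge 4k+2i-1$. There is $c>0$ such that for all large $n$ some cubical $d$-polytope $Q_n$ with $2^n$ vertices has
\[
f_i(Q_n)\ge c\,n^{k-1}f_i(C^n_d).
\]
In particular, the graph of a cubical $d$-polytope with $f_0$ vertices can have average degree $\Omega\big((\log f_0)^{\lfloor (d-1)/4\rfloor}\big)$.
\end{theorem}

The polytopes of Joswig and Ziegler, their generalization by Sanyal and Ziegler~\cite{SZ10}, and the polytopes of~\cite{AKN19} are projections of deformed $n$-cubes.
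Their boundaries are subcomplexes of the $n$-cube, so they have at most $n2^{n-1}$ edges.
We first build a small cubical polytope containing a dense bipartite graph, and then make exponentially many copies of this graph by folding the normal fan.
The folding step is the deformed cube construction of~\cite{JZ00,SZ10}, rewritten for normal fans so that it can be started from an arbitrary cubical polytope; a similar doubling appears in the polyhedral surfaces of McMullen, Schulz and Wills~\cite{MSW83}.

Notation is fixed in Section~\ref{sec:prelim}.
Section~\ref{sec:refine} gives a criterion for a refinement of a normal fan to come from a cubical polytope.
The small polytope is built in Section~\ref{sec:base} and folded in Section~\ref{sec:fold}.
Theorems~\ref{thm:five} and~\ref{thm:power} are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

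We use the terminology of~\cite{Zie95}. The number of $i$-faces of a polytope $Q$ is $f_i(Q)$.

\subsection{Normal fans}

Let $Q\subset\R^d$ be a $d$-polytope with support function $h_Q$.
The {\bf normal cone} of a nonempty face $F$ is denoted $N_F$; it has dimension $d-\dim F$.
We write $L(Q)$ for the vector space of functions $\R^d\to\R$ that are linear on each normal cone of $Q$.
If $\tau\in L(Q)$ and $K$ is large, then $Kh_Q+\tau$ is the support function of a polytope with the same normal fan as $Q$.

Suppose that $\rho\in L(Q)$ is positive away from the origin, and let $S=\{\rho=1\}$.
For a vertex $v$ of $Q$ we call the $(d-1)$-polytope $N_v\cap S$ a {\bf cell} of $Q$.
For $i\le d-1$, its faces of codimension $i$ correspond to the $i$-faces of $Q$ that contain $v$.

Throughout, $m=d-1$.
We identify $\R^m$ with the hyperplane $\{u_0=1\}$ of $\R^d$, and affine functions on $\R^m$ with their linear extensions to $\R^d$.

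\subsection{Perturbations}

Face numbers are lower semicontinuous in the Hausdorff metric~\cite[Section 5.3]{Gru03}. We use this as follows.

\begin{lemma}\label{lem:perturb}
Let $G\subset\R^m$ be a polytope defined by one nonconstant affine equation and finitely many affine inequalities, all of which are strict at some point of $G$.
Every sufficiently small perturbation of the coefficients defines an $(m-1)$-polytope $G'$, close to $G$, with $f_j(G')\ge f_j(G)$ for all $j$.
\end{lemma}

\subsection{Adjusting the number of vertices}

\begin{lemma}\label{lem:pad}
Let $Q$ be a cubical $d$-polytope with at most $2^{n-d+1}$ vertices.
There is a cubical $d$-polytope $Q'$ with exactly $2^n$ vertices and $f_i(Q')\ge 2^{d-1}\big(f_i(Q)-3^{d-1}\big)$ for $i\le d-2$.
\end{lemma}

\begin{proof}
Choose a point beyond one facet $F$ and beneath all the others, and send it to infinity by a projective transformation, in the direction orthogonal to $F$.
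The union of the image of $Q$ with its reflection in $F$ is a cubical polytope with $2f_i(Q)-f_i(F)$ faces of dimension $i\le d-2$.
After $d-1$ such doublings the inequalities hold, and the number of vertices is a multiple of $2^{d-1}$ not exceeding $2^n$.
Stacking a cube on a facet~\cite{Joc93} adds $2^{d-1}$ vertices and decreases no face number, so we can reach $2^n$.
\end{proof}

\section{Cubical refinements}\label{sec:refine}

Let $Q$ be a cubical $d$-polytope, let $\Phi\subset L(Q)$ be finite, and let $\phi=\max\Phi$ be the pointwise maximum.

\begin{definition}\label{def:adm}
The set $\Phi$ is {\bf admissible} if for every nonempty proper face $F$ of $Q$ and every $u$ in the relative interior of $N_F$ there is a subset $\Phi_u\subseteq\Phi$ such that
\begin{enumerate}[(a)]
\item all members of $\Phi_u$ take the value $\phi(u)$ at $u$, and $\phi=\max\Phi_u$ near $u$;
\item the polytope $T=\conv\,\Phi_u\subset L(Q)$ is a point, a segment or a quadrilateral;
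\item distinct members of $T$ have distinct restrictions to $N_F$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:refine}
If $\Phi$ is admissible, then there is a cubical $d$-polytope $Q'$ whose maximal normal cones arise by dividing each maximal normal cone of $Q$ into the domains of linearity of $\phi$.
In particular, $L(Q')$ contains $L(Q)$ and $\phi$, and $f_0(Q')\le|\Phi|f_0(Q)$.
\end{lemma}

\begin{proof}
Take $K$ so large that, for each $\tau\in\conv\,\Phi$, the function $Kh_Q+\tau$ is the support function of a polytope $Q_\tau$ with the same normal fan as $Q$.
Write $F_\tau$ for the face of $Q_\tau$ corresponding to a face $F$ of $Q$.
Increasing $K$, we may assume that $v_\tau\ne v'_{\tau'}$ whenever $v,v'$ are distinct vertices of $Q$.
Let $Q'=\conv\bigcup_{\tau\in\Phi}Q_\tau$.
Its support function is $Kh_Q+\phi$, so its maximal normal cones are as claimed.

Let $u$, $F$ and $T$ be as in Definition~\ref{def:adm}.
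The face $F'$ of $Q'$ with outer normal $u$ is the subdifferential of $h_{Q'}$ at $u$. By (a),
\[
F'=\conv\bigcup_{\tau\in\Phi_u}F_\tau=\bigcup_{\tau\in T}F_\tau ,
\]
where the second equality holds because convex combinations of the functions $\tau$ correspond to Minkowski combinations of the polytopes $F_\tau$.
The orthogonal projection onto the span of $N_F$ takes $F_\tau$ to the vector representing the restriction of $Kh_Q+\tau$ to $N_F$.
By (c), it maps $F'$ onto an affine copy of $T$, with fibers $F_\tau$.
In suitable coordinates, then,
\[
F'=\{(\tau,w)\mid \tau\in T,\ Aw\le b(\tau)\},
\]
where $b$ is affine and all fibers have the normal fan of $F$.
Hence $F'$ is combinatorially isomorphic to $T\times F$, which is a cube by (b).
\end{proof}

If $\psi\in L(Q)$ vanishes on no ray of the normal fan, then $\{\psi,-\psi\}$ is admissible, because every nonzero normal cone contains a ray.
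We call the passage from $Q$ to $Q'$ {\bf cutting by $\psi$}.
It splits in two each cell on which $\psi$ changes sign, and afterwards $|\psi|\in L(Q')$.

Our second admissible family comes from a function of two variables.

\begin{lemma}\label{lem:g}
There is a convex piecewise affine function $g:\R^2\to\R$, with eight domains of linearity, such that
\begin{enumerate}[(i)]
\item every vertex of the resulting subdivision of $\R^2$ lies in exactly four domains, and every edge contains a vertex;
\item $g(s,t)$ is nondecreasing in each variable, is independent of $s$ where $s\le0$, and is independent of $t$ where $t\le 0$;
\item $g(s,t)=2\max(s,t)-4$ where $\max(s,t)\ge4$, and $g\le 4$ elsewhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The subdivision defined by $g_0=\max(0,\,s-1,\,2s-4,\,2t-4)$ has two vertices, $(1,2)$ and $(3,3)$, and four unbounded edges. The points
\[
(1,1),\quad(3,1),\quad(4,4),\quad(\tfrac12,2)
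\]
lie on these four edges, and span a convex quadrilateral $W$ with both vertices in its interior.
Each side of $W$ lies in one domain of $g_0$.
The diagonals of $W$ meet at $o=(\frac{11}7,\frac{11}7)$.
Here $g_0(o)=\frac{12}{21}$, while linear interpolation of $g_0$ along the two diagonals gives the values $\frac{16}{21}$ and $\frac{18}{21}$.

Let $g=g_0$ outside the interior of $W$, let $g(o)=\frac{14}{21}$, and interpolate linearly on the four triangles with apex $o$.
As $g(o)>g_0(o)$, the function $g$ is strictly convex across the sides of $W$.
As $g(o)$ is less than both interpolated values, it is strictly convex across the four edges at $o$.
So $g$ is convex and (i) holds.
A convex function that agrees with $g_0$ outside a bounded set is nondecreasing in each variable.
The rest of (ii) and (iii) follows from $W\subseteq[\frac12,4]^2$.
\end{proof}

\section{Cap systems and the base polytope}\label{sec:base}

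Let $\Pi=\{x_1\ge0,\dots,x_N\ge0\}\subset\R^m$ be an $m$-polytope with $N$ facets, given by affine functions $x_j$.

\begin{definition}\label{def:caps}
A {\bf cap system} on $\Pi$ is a family of affine functions $\lambda_z$, indexed by the disjoint union of two finite nonempty sets $X$ and $Y$, such that
\begin{enumerate}[(a)]
\item the {\bf caps} $\Pi\cap\{\lambda_z\ge0\}$ with $z\in X$ are pairwise disjoint, and so are those with $z\in Y$;
\item $\Pi'=\Pi\cap\{\lambda_z\le0\text{ for all }z\}$ is an $m$-polytope, and the sets $G_z=\Pi'\cap\{\lambda_z=0\}$ are distinct facets of $\Pi'$, each meeting the interior of $\Pi$.
\end{enumerate}
\end{definition}

A cap from $X$ may meet many caps from $Y$, and this will be the source of the extra edges. We put
\[
H=|X|+|Y|,\qquad \Lambda=\max_z\lambda_z,\qquad \Sigma=\bigcup_zG_z=\Pi\cap\{\Lambda=0\},\qquad
r_i=\frac1H\sum_zf_{m-1-i}(G_z).
\]
Thus $r_i$ is the average number of faces of codimension $i$ in $G_z$. Note that
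\begin{equation}\label{eq:G}
G_z=\{\lambda_z=0,\ \ x_j\ge0\text{ for all }j,\ \ \lambda_{z'}\le\lambda_z\text{ for all }z'\ne z\},
\end{equation}
with strict inequalities on the relative interior.
By compactness and Lemma~\ref{lem:perturb}, a small perturbation of a cap system is a cap system, and its numbers $r_i$ are at least as large.

\begin{proposition}\label{prop:base}
Let a cap system on $\Pi$ be given.
After an arbitrarily small change in the constant terms of the $\lambda_z$, there are a cubical $d$-polytope $Q_1$ with at most $B=8H^2N^d$ vertices, functions $\rho,y\in L(Q_1)$, and an open neighborhood $U$ of $\Sigma$ in $\R^m$, such that
\begin{enumerate}[(i)]
\item $\rho$ is positive away from the origin, and $S=\{\rho=1\}$ contains $\Pi\cup U$;
\item $\Pi\cap\{y=0\}=\Sigma$, and $y=\Lambda$ on $U$;
\item exactly $H$ cells of $Q_1$ meet $U$, and they can be labeled $C_z$ so that $C_z\cap U=\{\lambda_z=\Lambda\}\cap U$.
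\end{enumerate}
\end{proposition}

\begin{proof}
Choose generic affine functions $\tilde x_j$ near $x_j$, so that the polytope $\tilde\Pi=\{\tilde x_j\ge0\text{ for all }j\}$ contains $\Pi$ in its interior, and choose a large number $\kappa$.
By compactness we may assume that the sets $\tilde\Pi\cap\{5+\kappa\lambda_z\ge0\}$ are pairwise disjoint for $z\in X$, and also for $z\in Y$.

Let $Q_0$ be the zonotope with support function $\sum_j|\tilde x_j|$.
Any $d$ of the $\tilde x_j$ are linearly independent, so $Q_0$ is cubical. It has at most $N^d$ vertices, and the cone over $\tilde\Pi$ is one of its maximal normal cones.
The function $\nu=\sum_j\max(0,-\tilde x_j)\in L(Q_0)$ vanishes on this cone and is positive elsewhere. Put
\[
\rho=u_0+\omega\nu,\qquad \psi_z=5u_0+\kappa\lambda_z-\omega\nu .
\]
For large $\omega$, compactness shows that $\rho$ is positive away from the origin, and that
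\begin{equation}\label{eq:disjoint}
\text{at each point of $S$, at most one $\psi_z$ with $z\in X$ and at most one with $z\in Y$ is nonnegative.}
\end{equation}

For a nonzero normal cone $N_F$ of $Q_0$ and a pair $(a,b)\in X\times Y$, let $E\subseteq\R^2$ be the affine hull of $(\psi_a,\psi_b)(N_F\cap S)$.
Subtract $c\rho$ from all $\psi_a$, $a\in X$, and $c'\rho$ from all $\psi_b$, $b\in Y$, where $c,c'>0$ are small and generic.
This preserves~\eqref{eq:disjoint}, and on $\tilde\Pi$ it amounts to a small change in the constant terms of the $\lambda_z$.
It translates each $E$ by $-(c,c')$. So, with $g$ as in Lemma~\ref{lem:g}, we may assume that
\begin{equation}\label{eq:generic}
\text{no $E$ of dimension $0$ lies on an edge of $g$, and no $E$ of dimension $1$ contains a vertex of $g$.}
\end{equation}

Let $\Phi$ consist of the functions $p\psi_a+q\psi_b+w\rho$, where $(a,b)\in X\times Y$ and $ps+qt+w$ is one of the eight affine pieces of $g$.
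Since $p,q\ge0$, the function $\phi=\max\Phi$ satisfies
\[
\phi=g\Big(\max_{a\in X}\psi_a,\ \max_{b\in Y}\psi_b\Big)\quad\text{on }S.
\]

We claim that $\Phi$ is admissible. Let $u\in S$ lie in the relative interior of $N_F$.
If $\psi_a(u)\ge0$ for some $a\in X$, then the first maximum equals $\psi_a$ near $u$, by~\eqref{eq:disjoint}.
Otherwise Lemma~\ref{lem:g}(ii) allows us to replace it near $u$ by any one $\psi_a$.
The same applies to $Y$, so $\phi=g(\psi_a,\psi_b)$ near $u$ in $S$, for a single pair $(a,b)$.
Let $\Phi_u$ come from this pair and from those pieces of $g$ whose domains contain $e=(\psi_a(u),\psi_b(u))$.
By Lemma~\ref{lem:g}(i), the convex hull $T_0$ of these pieces is a point, a segment or a quadrilateral.
It remains to show that distinct members of $T_0$ differ on $E$.
If they did not, then $e$ would lie on an edge of $g$, and $E$ would lie in the line where the two members agree.
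By~\eqref{eq:generic}, $E$ would be this line and $e$ would not be a vertex.
But then $E$ would be spanned by an edge and would contain a vertex, contradicting~\eqref{eq:generic}.

Lemma~\ref{lem:refine} now gives a cubical polytope $Q_1$ with at most $B$ vertices. Put
\[
y=\frac{\phi-6\rho}{2\kappa},\qquad U=\mathrm{int}\,\tilde\Pi\cap\{\Lambda>-1/\kappa\}.
\]
On $\tilde\Pi$ we have $\rho=1$ and $\psi_z=5+\kappa\lambda_z$.
By Lemma~\ref{lem:g}(iii), $y=\Lambda$ on $U$ and $y\le-1/\kappa$ on $\Pi\setminus U$.
This proves (i) and (ii).
The cells of $Q_1$ inside $\tilde\Pi$ are the domains of linearity of $y$, which gives (iii).
\end{proof}

\section{Folding}\label{sec:fold}

We now replace $\Sigma$ by $2^N$ nearby sheets, hinged along the facets of $\Pi$, and thicken each sheet to many layers.

\begin{proposition}\label{prop:fold}
For every cap system on $\Pi$ and every integer $M\ge2$ there is a cubical $d$-polytope $Q$ with
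\[
f_0(Q)\le 2^N(B+MH)\qquad\text{and}\qquad f_i(Q)\ge 2^{N-i}(M-1)H\,r_i\quad(1\le i\le d-2).
\]
\end{proposition}

\begin{proof}
Start with the polytope $Q_1$ of Proposition~\ref{prop:base}, and let $\eps>0$ be small. Define
\[
y_0=y-c_0\rho,\qquad y_j=|y_{j-1}|-\eps^j(x_j+c_j\rho)\quad(1\le j\le N),
\]
and cut successively by $y_0,\dots,y_{N-1}$, obtaining a cubical polytope $Q_2$.
This is legitimate: after the cut by $y_{j-1}$ the function $y_j$ is linear on each normal cone, and $c_j\in(0,\eps)$ can be chosen so that $y_j$ vanishes on no ray.
Finally, cut by the functions $y_N-\eps^N\delta_l\rho$, for generic numbers $0<\delta_1<\dots<\delta_M<\eps$. Call the result $Q$.

\emph{Counting vertices.}
Let $Z=\{u\in S\mid 0\le y_N(u)\le\eps^{N+1}\}$, and put $a_j=|y_{j-1}|/\eps^j\ge0$. On $S$ we have
\[
a_N=x_N+c_N+y_N/\eps^N,\qquad a_j=x_j+c_j\pm\eps a_{j+1}\quad(j<N).
\]
As $S$ is compact, downward induction gives $a_j=x_j+O(\eps)$ on $Z$.
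Hence $x_j\ge-O(\eps)$ for all $j$, and $y=O(\eps)$, on $Z$.
The points of $S$ where all $x_j\ge0$ and $y=0$ form the set $\Sigma$. Therefore $Z\subset U$ when $\eps$ is small.

The polytope $Q_2$ has at most $2^NB$ cells. Those that meet $Z$ are among the $2^NH$ sets
\[
D(z,\eta)=\{u\in C_z\mid \eta_jy_{j-1}(u)\ge0\text{ for }1\le j\le N\},\qquad \eta\in\{1,-1\}^N .
\]
The last $M$ cuts divide each of these into at most $M+1$ parts, and do not affect the other cells. This proves the bound on $f_0(Q)$.

\emph{Counting faces.}
Fix $z$, $\eta$ and $\delta\in[0,\eps]$. Define affine functions on $\R^m$ by
\begin{align*}
b_0&=\lambda_z-c_0,& b_j&=\eta_jb_{j-1}-\eps^j(x_j+c_j)&&(1\le j\le N),\\
\alpha_N&=x_N+c_N+\delta,& \alpha_j&=x_j+c_j+\eps\eta_{j+1}\alpha_{j+1}&&(1\le j<N).
\end{align*}
By induction on $j$, a point of $C_z\cap U$ belongs to $D(z,\eta)$ if and only if $\eta_jb_{j-1}\ge0$ for all $j$, and then $y_j=b_j$ at this point.
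By downward induction, the equation $b_N=\eps^N\delta$ is equivalent to each of the equations $\eta_jb_{j-1}=\eps^j\alpha_j$.
So the intersection of $D(z,\eta)$ with $\{y_N=\eps^N\delta\}$ is the part in $U$ of
\begin{equation}\label{eq:sheet}
\{\lambda_z=c_0+\eps\eta_1\alpha_1,\ \ \alpha_j\ge0\text{ for all }j,\ \ \lambda_{z'}\le\lambda_z\text{ for all }z'\ne z\}.
\end{equation}
The coefficients in~\eqref{eq:sheet} differ from those in~\eqref{eq:G} by $O(\eps)$.
By Lemma~\ref{lem:perturb}, for small $\eps$ the set~\eqref{eq:sheet} is an $(m-1)$-polytope contained in $U$, with at least as many faces of each dimension as $G_z$.

It follows that, for $1\le l<M$, the set
\[
D(z,\eta)\cap\{\delta_l\le y_N/\eps^N\le\delta_{l+1}\}
\]
is $m$-dimensional, and so is a cell of $Q$. Different triples $(z,\eta,l)$ give different cells.
For generic $\delta\in(\delta_l,\delta_{l+1})$, the polytope~\eqref{eq:sheet} is a section of this cell by a hyperplane that misses its vertices.
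Thus the cell has at least $f_{m-1-i}(G_z)$ faces of codimension $i$.
Each $i$-face of $Q$ has $2^i$ vertices, so summing over the triples gives $2^if_i(Q)\ge2^N(M-1)Hr_i$.
\end{proof}

\begin{corollary}\label{cor:main}
Fix $d$ and $1\le i\le d-2$.
Suppose that for each large $n$ we have a cap system on a $(d-1)$-polytope with $N\le n-\sqrt n$ facets, with $H$ bounded by a polynomial in $n$.
Then there are cubical $d$-polytopes $Q_n$ with $2^n$ vertices and
\[
f_i(Q_n)\ge(1-o(1))\,2^{n-i}\,r_i .
\]
\end{corollary}

\begin{proof}
Let $M$ be the largest integer with $B+MH\le2^{n-N-d+1}$.
Since $B$ and $H$ grow polynomially, $(M-1)H=(1-o(1))2^{n-N-d+1}$.
Apply Proposition~\ref{prop:fold}, and then Lemma~\ref{lem:pad}.
\end{proof}

\section{The counterexamples}\label{sec:proofs}

To exceed $n2^{n-1}$ edges, we need a cap system in which the average $G_z$ has substantially more facets than $\Pi$ itself.

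\subsection{Dimension five}

\begin{proposition}\label{prop:cyclic}
Let $k\ge3$ and $N=2k+2$. The polar of the cyclic $4$-polytope with $N$ vertices has a cap system with $H=2k-2$ and $r_1\ge\frac52k-3$.
\end{proposition}

\begin{proof}
Let $\Pi$ be this simple polytope, with facets $F_j=\Pi\cap\{x_j=0\}$ indexed modulo $N$.
By Gale's evenness condition, its vertices are the points
\[
v_{ab}=F_a\cap F_{a+1}\cap F_b\cap F_{b+1},
\]
where $a$ and $b$ are at cyclic distance at least $2$.
The face $R_a=F_a\cap F_{a+1}$ is a polygon with vertices $v_{a,a+2},v_{a,a+3},\dots,v_{a,a-2},v_{a-1,a+1}$, in this order. Put
\[
X=\{1,\dots,k-1\},\qquad Y=\{k+2,\dots,2k\},
\]
and
\[
V_a=\{v_{ab}\mid a+3\le b\le 2k\}\quad(a\in X),\qquad
V_b=\{v_{ab}\mid 1\le a\le b-3\}\quad(b\in Y).
\]
In each of these vertices the two indices are at cyclic distance at least $3$.
The set $V_z$ consists of consecutive vertices of $R_z$, so there is an affine function $\mu_z$ that is positive on $V_z$ and negative at the other vertices of $R_z$.
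For a large number $t$, define
\[
\lambda_z=\mu_z-t\,(x_z+x_{z+1}).
\]

We first check that the polygons $P_z=R_z\cap\{\mu_z\ge0\}$ are pairwise disjoint within each family.
The edge $R_z\cap R_{z+1}$ has endpoints $v_{z,z+2}$ and $v_{z-1,z+1}$. Neither belongs to $V_z$, so this edge misses $P_z$.
If $z+2\le z'$ lie in the same family, then $R_z\cap R_{z'}$ is the single vertex $v_{zz'}$.
It does not belong to $V_{z'}$ if the family is $X$, and it does not belong to $V_z$ if the family is $Y$.
As $t\to\infty$ the cap $\Pi\cap\{\lambda_z\ge0\}$ shrinks to $P_z$, so Definition~\ref{def:caps}(a) holds for large $t$.

Now let $a\in X$ and $v=v_{ab}\in V_a$. Use the coordinates $\xi=t\,(x_a,x_{a+1},x_b,x_{b+1})$, and let $t\to\infty$ with $\xi$ in a fixed large ball. Then
\[
\lambda_a\to\mu_a(v)-\xi_1-\xi_2,\qquad\text{and, if }b\in X\cup Y,\qquad \lambda_b\to\mu_b(v)-\xi_3-\xi_4 .
\]
Here $\mu_a(v)>0$, while $\mu_b(v)$ is positive for $b\in Y$ and negative for $b\in X$.
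All other $\lambda_z$ tend to $-\infty$, because $v\notin R_z$.
So near $v$ the polytope $\Pi'$ is a small perturbation of a product of two quadrants, in which the corner of the first is cut off by $\lambda_a$, and the corner of the second is cut off by $\lambda_b$ exactly when $b\in Y$.
This product is simple, so its face structure survives the perturbation.
Hence $G_a$ is a facet of $\Pi'$ that meets the interior of $\Pi$ and differs from all other $G_z$.
Moreover, $G_a$ has a facet on $F_b$, and another on $G_b$ if $b\in Y$.

Letting $b$ vary, we find that $G_a$ has at least $(2k-a-2)+(k-1)$ facets.
The average of this number over $a\in X$ is $\frac52k-3$.
The substitution $z\mapsto2k+1-z$ interchanges the two families, so the same holds for $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Multiply the polytope and the caps of Proposition~\ref{prop:cyclic} by a $(d-5)$-cube.
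This gives a cap system on a $(d-1)$-polytope with $N=2k+2d-8$ facets and $r_1\ge\frac52k-3$.
Take $k$ maximal subject to $N\le n-\sqrt n$.
Then $r_1\ge(\frac54-o(1))n$, and Corollary~\ref{cor:main} gives
\[
f_1(Q_n)\ge\left(\tfrac54-o(1)\right)n2^{n-1}.
\]

Let $d=5$. Counting incidences between ridges and facets gives $f_3=4f_4$, and summing Euler's relation over the vertex figures gives $2f_1-4f_2+8f_3-16f_4=0$.
With Euler's relation for the polytope itself, we obtain
\[
f_4=\tfrac12f_1-f_0+2,\qquad f_3=4f_4,\qquad f_2=\tfrac12f_1+4f_4 .
\]
These identities hold for both $Q_n$ and $C^n_5$, and $f_0=o(f_1)$ in both cases. The second assertion follows.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Put $s=\lfloor n/4\rfloor$.
Let $P$ be the polar of the cyclic $2k$-polytope with $s$ vertices, so that $f_0(P)=\Theta(s^k)$.
Let $e=d-1-4k\ge2(i-1)$.
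Let $P'$ be the polar of the cyclic $e$-polytope with $s$ vertices if $e\ge2$, and a point or a segment if $e=0$ or $1$.
By neighborliness, $P'$ has $\binom s{i-1}$ faces of codimension $i-1$.

Take $\Pi=P\times P\times P'$, which has at most $3s$ facets.
Cut off the vertices of $P$ by pairwise disjoint caps, and let $\bar P$ be the truncated polytope.
Let $X$ index these caps in the first factor of $\Pi$, and let $Y$ index them in the second.
This is a cap system with $H=2f_0(P)$ and $\Pi'=\bar P\times\bar P\times P'$.
Every $G_z$ is the product of a $(2k-1)$-simplex, $\bar P$ and $P'$.
Since $\bar P$ has more than $f_0(P)$ facets,
\[
r_i\ge f_0(P)\binom s{i-1}=\Omega(n^{k+i-1}).
\]
Corollary~\ref{cor:main} gives $f_i(Q_n)=\Omega(n^{k+i-1}2^n)$, whereas $f_i(C^n_d)=\binom ni2^{n-i}$.
For the last assertion take $i=1$ and $k=\lfloor(d-1)/4\rfloor$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

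\subsection{Dimension four}

We were not able to settle Conjecture~\ref{conj:K} for $d=4$.
For a cap system on a $3$-polytope, planarity gives $r_1\le N+6$, so Corollary~\ref{cor:main} yields no counterexample.

\begin{question}
Does every cubical $4$-polytope with $2^n$ vertices have at most $n2^{n-1}$ edges?
\end{question}

\subsection{The order of growth}

Since $g^c_1=f_0-2^d$ and $g^c_2=2f_1-(d+1)f_0+2^d$, Theorem~\ref{thm:power} shows that any nonlinear bound on cubical $g$-vectors must allow $g^c_2$ to be of order $g^c_1(\log g^c_1)^{\lfloor(d-1)/4\rfloor}$.
Our results do not decide the linear problem, namely whether the cone studied in~\cite{AKN19} equals the nonnegative orthant.
Nor do they show that the number of facets can exceed that of $C^n_d$ by an unbounded factor.

\begin{question}
For fixed $d$, is the number of faces of a cubical $d$-polytope at most $f_0(\log f_0)^{O(1)}$?
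\end{question}

\begin{thebibliography}{MSW83}

\bibitem[Adi96]{Adi96}
R.~M. Adin.
A new cubical $h$-vector.
{\em Discrete Math.}, 157:3--14, 1996.

\bibitem[AKN19]{AKN19}
R.~M. Adin, D.~Kalmanovich, and E.~Nevo.
On the cone of $f$-vectors of cubical polytopes.
{\em Proc. Amer. Math. Soc.}, 147:1851--1866, 2019.

\bibitem[AH25]{AH25}
S.~Avvakumov and A.~Hubard.
Cubulating the sphere with many facets.
arXiv:2503.18047.

\bibitem[BBC97]{BBC97}
E.~K. Babson, L.~J. Billera, and C.~S. Chan.
Neighborly cubical spheres and a cubical lower bound conjecture.
{\em Israel J. Math.}, 102:297--315, 1997.

\bibitem[Fol26]{Fol26}
C.~Folkerts.
The lower bound theorem for cubical polytopes.
arXiv:2612.40165.

\bibitem[Gr\"u03]{Gru03}
B.~Gr\"unbaum.
{\em Convex Polytopes}, second edition.
Springer, 2003.

\bibitem[Joc93]{Joc93}
W.~Jockusch.
The lower and upper bound problems for cubical polytopes.
{\em Discrete Comput. Geom.}, 9:159--163, 1993.

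\bibitem[JZ00]{JZ00}
M.~Joswig and G.~M. Ziegler.
Neighborly cubical polytopes.
{\em Discrete Comput. Geom.}, 24:325--344, 2000.

\bibitem[McM70]{McM70}
P.~McMullen.
The maximum numbers of faces of a convex polytope.
{\em Mathematika}, 17:179--184, 1970.

\bibitem[MSW83]{MSW83}
P.~McMullen, C.~Schulz, and J.~M. Wills.
Polyhedral $2$-manifolds in $E^3$ with unusually large genus.
{\em Israel J. Math.}, 46:127--144, 1983.

\bibitem[SZ10]{SZ10}
R.~Sanyal and G.~M. Ziegler.
Construction and analysis of projected deformed products.
{\em Discrete Comput. Geom.}, 43:412--435, 2010.

\bibitem[Zie95]{Zie95}
G.~M. Ziegler.
{\em Lectures on Polytopes}.
Springer, 1995.

\end{thebibliography}
\end{document}
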